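\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbf Z}\newcommand{\R}{\mathbf R}\newcommand{\Hh}{\mathbf H}
\newcommand{\E}{\mathbf E}\newcommand{\p}{\mathbf P}\newcommand{\A}{\mathbb A}
\newcommand{\CF}{\mathcal F}\newcommand{\CG}{\mathcal G}\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}\newcommand{\CS}{\mathcal S}\newcommand{\CZ}{\mathcal Z}
\newcommand{\SLE}{\mathrm{SLE}}\newcommand{\im}{\mathrm{Im}\,}\newcommand{\var}{\mathrm{Var}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Universality for $\SLE(4)$ with integer heights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the chordal contour of the planar discrete Gaussian model, or integer-valued Gaussian free field, converges to an $\SLE(4;\rho_L,\rho_R)$ curve at every temperature in the rough phase. The convergence is uniform and holds jointly with the height function. This settles the chordal form of Sheffield's universality conjecture for the basic model with discrete heights. The main step is to show that a height gap emerges along the contour; at high temperature it is much larger than the lattice step. We take the known convergence of the field as input, and identify the gap by an extremal argument and an exact sign-flip symmetry.
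\end{abstract}

\section{Introduction}

A rough random surface in two dimensions should be universal in two senses. Averages of its height should converge to a Gaussian free field (GFF), and its contours should converge to the $\SLE(4)$ curves that serve as level lines of that field. The second statement does not follow formally from the first, because a contour depends on microscopic signs. Schramm and Sheffield proved it for the discrete GFF \cite{SS09,SS13}, and Miller for real-valued surfaces with uniformly convex potentials \cite{M10}. The preprint \cite{OAIb} proves it for uniform real Lipschitz functions. Sheffield \cite[Problem 10.1.3]{S05} conjectured it for all convex nearest-neighbor potentials in a rough phase.

Integer-valued surfaces have a rough phase at high temperature \cite{FS81}, and their field limits are now known in several models \cite{BPR,DKLM,ADHLMa,OAIa}. For their curves, the closest result is the convergence of the four-state random-cluster loops to $\mathrm{CLE}(4)$ \cite{ADHLMb}. There the boundary values along a lattice loop are known exactly and already match the continuum ones. In the interior of a rough phase the lattice step is smaller than the jump across a continuum level line, and the difference must be produced by entropic repulsion. The proofs of this \emph{height gap} in \cite{SS09,M10} use small shifts of the field, together with linearity of the mean or the Helffer--Sj\"ostrand representation. None of these is available for integer heights.

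\subsection{Main Results}

Let $D$ be a Jordan domain with distinct boundary points $x,y$. Let $D_n$ be bounded by a simple cycle of $n^{-1}\Z^2$ with two marked edges, and assume that its two boundary arcs converge uniformly to those of $(D,x,y)$. The \emph{discrete Gaussian model} at temperature $\beta$ is the random function $h_n$ on the vertices, with values in $\Z+\frac12$ and weight
\begin{equation}\label{weight}
\exp\Big(-\frac1{2\beta}\sum_{v\sim v'}(h_n(v)-h_n(v'))^2\Big).
\end{equation}
The shift by $\frac12$ only serves to put the contour at level zero. Fix $a,b\in\{\frac12,\frac32,\dots\}$ and set $h_n=a$ on the left arc and $h_n=-b$ on the right arc.

As in \cite{M10}, we resolve ambiguities by adding to every square its diagonal in direction $(1,-1)$. Diagonals do not enter \eqref{weight}. The \emph{interface} $\gamma_n$ is the path through midpoints of edges of this triangulation which joins the marked edges and has positive heights on its left and negative heights on its right.

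The rough phase is the interval $[\beta_c,\infty)$ on which the variance at the center of a box with constant boundary values is unbounded. The only fact we use about it is the following recent theorem. For large $\beta$, the corresponding result on the torus and in infinite volume is due to Bauerschmidt, Park and Rodriguez \cite{BPR}.

\begin{theorem}[{\cite[Sections 2 and 3]{OAIa}}]\label{input}
For each $\beta\ge\beta_c$ there is $\sigma=\sigma(\beta)>0$ with the following property. Let $h$ be the model on $[0,1]^2\cap n^{-1}\Z^2$ with either free or constant boundary conditions. Then for $\psi\in C_c^\infty((0,1)^2)$,
\[
\log\E\exp\sum_{v\sim v'}(h(v)-h(v'))(\psi(v)-\psi(v'))\longrightarrow\frac{\sigma^2}2\int|\nabla\psi|^2 .
\]
\end{theorem}

Let $\Gamma_O$ be the zero-boundary GFF in $O$, with covariance $G_O=(-\Delta)^{-1}$, and put
\[
\lambda=\sigma\sqrt{\pi/8}.
\]

\begin{theorem}\label{main}
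For every $\beta\ge\beta_c$ and all $a,b$ as above, $(h_n,\gamma_n)$ converges in law to $(\Phi,\eta)$. Here $\Phi$ is $\sigma\Gamma_D$ plus the harmonic function with boundary values $a$ and $-b$, and $\eta$ is its zero level line from $x$ to $y$. The field converges against smooth compactly supported test functions, and the curve converges uniformly up to reparameterization. In particular, $\gamma_n$ converges to
\[
\SLE\big(4;\ a/\lambda-1,\ b/\lambda-1\big).
\]
\end{theorem}

The choice $a=b=\frac12$ is the usual Dobrushin boundary condition. By \cite{BPR,OAIa}, $\sigma^2\sim\beta$ as $\beta\to\infty$, so the gap $2\lambda$ can be arbitrarily large. Our proof also shows $2\lambda\ge1$, which recovers the universal bound $\sigma^2\ge2/\pi$ of \cite{OAIa}. We do not treat the full collection of contour loops, nor potentials other than the quadratic one.

\subsection{Overview of Level Lines}\label{levellines}

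Work in the upper half-plane $\Hh$, with $x=0$ and $y=\infty$. A continuous function $W$ drives hulls $\CK_t$ and conformal maps $g_t\colon\Hh\setminus\CK_t\to\Hh$ by $\partial_tg_t=2/(g_t-W_t)$. For $\rho_L,\rho_R>-2$, the process $\SLE(4;\rho_L,\rho_R)$ is the solution, unique in law, of
\begin{equation}\label{sde}
W_t=2B_t-\tfrac{\rho_L}2V^L_t-\tfrac{\rho_R}2V^R_t,\qquad V^{q}_t=\int_0^t\frac{2\,ds}{V^q_s-W_s}\quad(q=L,R),
\end{equation}
with $V^L\le W\le V^R$, where $B$ is a Brownian motion and the collision times have zero Lebesgue measure \cite{MS16}.

For $\rho_L=a/\lambda-1$ and $\rho_R=b/\lambda-1$ it is generated by a simple curve $\eta$, which may touch $\R$. There is a unique coupling with $\Phi$ in which, given $\eta[0,t]$, the field is a GFF with boundary values $\lambda$ on the left of $\eta$, $-\lambda$ on its right, and the old values on $\R$. In this coupling $\eta$ is a function of $\Phi$, and its reversal is the level line of $-\Phi$ from $\infty$ to $0$. See \cite{SS13} and \cite[Section 1.1]{WW17}.

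\subsection{Strategy of Proof}

We do not construct a limiting picture near a typical point of the interface, as is done in \cite{SS09,M10}. We take a subsequential limit first. It is a Loewner chain coupled with a GFF, with unknown boundary values. Symmetry of the law alone does not determine these values: the curve could follow level lines of random, varying heights. Compare the drift parameter in the $\mathrm{CLE}(4)$ percolations of \cite{MSW17}.

\subsubsection*{Main Steps}
\begin{enumerate}
\item The boundary values are bounded, and the class of limit laws is compact and stable under conditioning and scaling.
\item Let $M$ be the essential supremum of their absolute values. Zooming in on nearly extremal points produces a limit law in which one side, say the left, has the constant value $M$.
\item Flip all sign clusters that are not attached to the boundary. This preserves the lattice law, and the old and new interfaces share a macroscopic arc with its two sides exchanged. So the right side attains the value $-M$.
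\item A second zoom gives constant values $M$ and $-M$ on the two sides. It\^o's formula then forces $M=\lambda$, and a comparison with continuum level lines finishes the proof.
\end{enumerate}

\subsection{Outline}

Section 2 fixes notation and recalls the correlation inequalities. Section 3 extends Theorem \ref{input} to the domains and boundary conditions we need. Section 4 proves crossing estimates and bounds the boundary values. Section 5 constructs the class of limit laws, Section 6 identifies the gap, and Section 7 proves Theorem \ref{main}.

\section{Setup and Notation}

We call the elements of $\Z+\frac12$ \emph{heights} and those of $\frac12\Z$ \emph{levels}. Reflection in a level permutes the heights.

\subsection{Cable Fields}

Following \cite{L16}, we extend the field to the edges of the square grid. Let $O$ be a bounded open set. The \emph{data} $\xi$ assign a number to each place where the grid leaves $O$; the two sides of a slit count separately. The \emph{cable field} with data $\xi$ is the GFF on the grid in $O$, with variance $\beta$ per edge, conditioned to be a height at every vertex. Its vertex values have the weight \eqref{weight}, except that an edge cut to a fraction $s$ of its length has conductance $1/s$. The edges are filled with Brownian bridges. We write $h(f)$ for the Riemann sum of $hf$ over the vertices. A \emph{bump} is a smooth nonnegative function of integral one.

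A \emph{stopping set} is a random closed set $A$, connected to $\partial O$, such that for each open $U$ the event $\{A\cap U=\emptyset\}$, and $A$ on that event, are determined by the field outside $U$. Given the $\sigma$-algebra $\CF_A$ generated by $A$ and the field on it, the field in $O\setminus A$ is again a cable field. There are two main examples.
\begin{itemize}
\item The triangles crossed by the interface up to a stopping time.
\item The \emph{cluster} of $\{h>k\}$ attached to a part of the boundary. This is the closure $C$ of the union of the components of $\{h>k\}$ that reach that part. Its \emph{mass} is $\nu(f)=(h-k)(f\mathbf 1_C)$. Exploring it creates new boundary with data $k$.
\end{itemize}

\subsection{Correlation Inequalities}

\begin{enumerate}
\item[(M)] The field is stochastically increasing in $\xi$.
\item[(A)] Let $k$ be a level, and suppose $\xi\ge k$ or $\xi\le k$. Given $|h-k|$, the components of $\{h\ne k\}$ not attached to the boundary have independent fair signs. Moreover, $|h-k|$ decreases stochastically if the data are moved toward $k$, or if $O$ is made smaller with data $k$ on the new boundary.
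\item[(G)] Let $Q_O(f)$ be the variance of $h(f)$ when the data are a constant height. For arbitrary data,
\[
\var\, h(f)\ge Q_O(f),\qquad \log\E e^{h(f)}\ge\E h(f)+\tfrac12Q_O(f).
\]
When the data are a constant height, centered exponential moments increase if $O$ is enlarged or edges are deleted, and are at most those of the real-valued field. Finally, with data measured from a fixed height, the partition function satisfies
\begin{equation}\label{rsd}
\CZ(\xi+\xi')\CZ(\xi-\xi')\CZ(0)^2\ge\CZ(\xi)^2\CZ(\xi')^2 .
\end{equation}
\end{enumerate}

Property (M) is the FKG lattice condition. Property (A) is the absolute-value FKG inequality \cite{LO24,Lam22}: after subdividing the edges, the signs given $|h-k|$ form a ferromagnetic Ising model, and Griffiths' inequality yields the lattice condition for $|h-k|$. Property (G) consists of the inequalities of Regev and Stephens-Davidowitz \cite{RS17}; see also \cite{AHPS} and \cite[Lemma 2.1]{OAIa}.

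Suppose $\xi\ge k$ and $f\ge0$. Then $\E(h-k)(f)$ is the expected mass of the boundary cluster. Also, $\E e^{(h-k)(f)}$ is the expectation of an increasing function of $|h-k|$, as one sees by averaging over the signs. So (A) applies to both quantities. By (M) and (G), bounded data give bounded exponential moments for $h(f)$. We use the resulting uniform integrability without comment.

\subsection{Limits of Domains}

The mesh always tends to zero as $n\to\infty$, and we pass to subsequences freely. We write $O_n\to O$ if the complements converge in the Hausdorff metric of the sphere and their components have diameters bounded below. The limit may be unbounded. By the Beurling estimate, Green's functions and Brownian exit times then converge.

A simply connected domain is viewed from a marked point, rescaled to have conformal radius one there. \emph{Conformal distance} is distance in the closed unit disk after uniformizing. A connected set of diameter $r$ that touches the boundary has conformal diameter $O(\sqrt r)$. By compactness, a statement proved for every convergent sequence of domains holds uniformly, so it applies to the random domains left by an exploration.

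We say that $h_n$ has a \emph{free field limit} with boundary function $H$ if $H$ is a deterministic harmonic function and
\[
\log\E e^{h_n(f)}\to H(f)+\tfrac12\sigma^2G_O(f,f),\qquad f\in C_c^\infty(O).
\]

\section{Field Limits}

\subsection{Constant Data and Local Sets}

\begin{proposition}\label{const}
If $O_n\to O$ and the data are a constant height $k$, then $h_n$ has a free field limit with $H=k$. The same holds for test functions not supported in $O$, if $h_n$ is extended by $k$.
\end{proposition}

\begin{proof}
Subtract $k$, and put $Y_\psi=h_n(-\Delta\psi)$ for $\psi\in C_c^\infty(O)$. Comparison with a free square containing the support gives $\limsup\log\E e^{Y_\psi}\le\frac12\sigma^2\|\nabla\psi\|^2$, by (G) and Theorem \ref{input}. Hence $\sigma^2\|\nabla\psi\|^2-\lim\var\,Y_\psi$ is a nonnegative quadratic form in $\psi$.

By comparison with a pinned square, this form vanishes when $\psi$ is supported in a square contained in $O$. By a partition of unity it vanishes identically. The lower bound in (G) now gives the convergence of $\E e^{Y_\psi}$. For general $f$, approximate $G_Of$ by such functions $\psi$ in the Dirichlet norm, and bound the error by the real-valued field.
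\end{proof}

\begin{lemma}\label{local}
Suppose that $h_n$ has a free field limit $\Phi$.
\begin{enumerate}
\item[(a)] Let $U\Subset O$ be a finite union of disks and $\psi\in C_c^\infty(U)$. The conditional expectation of $e^{h_n(-\Delta\psi)}$ given the field outside $U$ converges in $L^1$ to $e^{\sigma^2\|\nabla\psi\|^2/2}$.
\item[(b)] Every joint limit $A$ of stopping sets $A_n$ is a local set of $\Phi$.
\end{enumerate}
\end{lemma}

Part (b) means that $\Phi=H_A+\sigma\Gamma_{O\setminus A}$, where the distribution $H_A$ is harmonic off $A$ and the second term is a GFF conditionally on $\CG_A$. Here $\CG_A$ is generated by $A$, $H_A$ and any limits of $\CF_{A_n}$-measurable variables. The distribution $H_A$ is a function of $(\Phi,A)$ \cite{SS13}.

\begin{proof}
Let $m_n$ be the conditional mean of $h_n(-\Delta\psi)$. By (G) and Proposition \ref{const}, the conditional exponential moments for $\pm\psi$ are at least
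\[
\exp\big(\pm m_n+\tfrac12\sigma^2\|\nabla\psi\|^2-o(1)\big).
\]
Both have expectation tending to $e^{\sigma^2\|\nabla\psi\|^2/2}$. Adding them gives $\E\cosh m_n\to1$, and (a) follows.

Thus the zero-boundary part of $\Phi$ in $U$ is independent of all limits of variables determined outside $U$. This is the criterion for locality in \cite[Lemma 3.9]{SS13}.
\end{proof}

Write $G_A=G_{O\setminus A}$. For nested local sets $A\subset A'$, computing $\E[e^{\Phi(f)}|\CG_A]$ in two ways gives
\begin{equation}\label{expmart}
\E\Big[\exp\Big(H_{A'}(f)-H_A(f)-\tfrac12\sigma^2(G_A-G_{A'})(f,f)\Big)\Big|\CG_A\Big]=1 .
\end{equation}
We do not claim that $H_A$ is determined by the lattice information $\CF_{A_n}$. Proposition \ref{refresh} deals with this point.

Let $X$ be an independent planar Brownian motion and $\tau_A$ its exit time from $O\setminus A$. If $H_A$ is bounded off $A$, define the boundary value $U_A=\lim_{t\uparrow\tau_A}H_A(X_t)$.

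\begin{lemma}\label{samevalue}
Let $A\subset A'$ be nested local sets connected to the boundary, with $H_A$ bounded off $A$. On $\{\tau_A=\tau_{A'}\}$, we have $H_{A'}(X_{\tau_A-\eps})\to U_A$ in probability as $\eps\to0$.
\end{lemma}

\begin{proof}
Let $q(z)$ be the probability that Brownian motion from $z$ hits $A'$ strictly before leaving $O\setminus A$. On the stated event, $q(X_t)\to0$ as $t\uparrow\tau_A$, by L\'evy's zero-one law. By the Beurling estimate, the ratio of the conformal radii of $O\setminus A$ and $O\setminus A'$ at $X_t$ then tends to one.

Let $f$ be a radial bump around $X_{\tau_A-\eps}$, of radius half the distance to $A\cup\partial O$. It depends only on $A$ and $X$. Put $T=(G_A-G_{A'})(f,f)$, so that $T\to0$ on the event. Applying \eqref{expmart} to multiples of $f$ gives
\[
\p\big[|H_{A'}(f)-H_A(f)|>s,\ T<s'\big]\le2e^{-s^2/(2\sigma^2s')},
\]
which proves the lemma.
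\end{proof}

\subsection{Boundary Behavior}

The next estimate adapts a computation for first passage sets from \cite{ALSa}.

\begin{lemma}\label{arm}
Let the data be a constant height $\ell+k$, where $k$ is a positive integer. Let $C$ be the boundary cluster of $\{h>\ell\}$.
\begin{enumerate}
\item[(a)] For each compact $F\subset O$, $\liminf\p[C\cap F=\emptyset]>0$.
\item[(b)] If $B(z,r)\subset O$, then $\limsup\p[C\cap B(z,\delta r)\neq\emptyset]=O(k(\log1/\delta)^{-1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be a bump and $T=(G_O-G_{O\setminus C})(f,f)$. Apply Proposition \ref{const} to $-tf$, in $O$ and in $O\setminus C$. This gives $\E\exp(-t\nu(f)-\frac12\sigma^2t^2T)\to e^{-tk}$. Since $\nu\ge0$,
\[
\liminf\E e^{-\sigma^2t^2T/2}\ge e^{-tk},\qquad t>0.
\]
For (a), take $f$ positive near $F$. Then $T\ge c>0$ whenever $C$ meets $F$, and we choose $t$ large. For (b), take $f$ at scale $\delta r$. Then $T\ge\frac1{2\pi}\log(1/\delta)-O(1)$ whenever $C$ meets the ball, and we choose $t=(\log1/\delta)^{-1/2}$.
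\end{proof}

\begin{lemma}\label{bdry}
Let $k$ be a level, $|\xi|\le K$, and $f$ a bump supported in $B(z,\delta r)$. Suppose that $\xi\le k$ on the part of $\partial O_n$ reachable from the support of $f$ within $O_n\cap B(z,r)$. Then
\[
\limsup\E(h-k)(f)\le C_K(1+G_O(f,f))^{1/2}(\log1/\delta)^{-1/4}.
\]
The reflected statement also holds.
\end{lemma}

In particular, the bound tends to zero with $\delta$ if $f$ lives at scale $\delta r$ and the boundary meets $B(z,\delta r)$.

\begin{proof}
We may take $K$ to be a height. By (M), raise the data to $k$ on the reachable part and to $K$ elsewhere. By (A) at level $K$, pinning the circle $\partial B(z,r)$ to $K$ increases the mean.

The mean of $(h-k)(f)$ is now $\E\nu(f)$, where $\nu$ is the mass of the cluster of $\{h>k\}$ attached to the circle. By (M) and (G), $\E\nu(f)^2\le C_K(1+G_O(f,f))+o(1)$. Moreover, $\nu(f)=0$ unless the cluster meets $B(z,\delta r)$. By (A) at level $k$, this becomes more likely when all boundary inside the circle is removed. Lemma \ref{arm}(b) and the Cauchy--Schwarz inequality finish the proof.
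\end{proof}

\subsection{Two Boundary Heights}

\begin{proposition}\label{two}
Let $k<k'$ be heights and let $O_n\to O$ be simply connected. Suppose the data are $k'$ on finitely many boundary arcs and $k$ on the rest, and that the endpoints of the arcs converge as prime ends. Let $H$ be the harmonic extension of the limiting data.
\begin{enumerate}
\item[(a)] $\E h_n(f)\to H(f)$.
\item[(b)] Suppose the arcs carrying $k'$ converge to a compact set that meets the limit of the other arcs in finitely many points. Then for $f\ge0$,
\[
\limsup\log\E e^{h_n(f)}\le H(f)+\tfrac12\sigma^2G_O(f,f).
\]
The reflected statement also holds.
\item[(c)] The field in Theorem \ref{main} has a free field limit with boundary values $a,-b$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: separated boundaries.} Drop simple connectivity. Suppose that the data are $k'$ on $S_n$ and $k$ on $S_n'$, where the limits are disjoint and that of $S_n$ is compact. Measure the data from $k$ and put $j=k'-k$.

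Let $F$ be a finite union of closed disks in $O$. When the data on $S_n$ equal $i$, let $p_i$ be the law of the vertex values in $F$, and let $\CZ_i$ be the partition function. Let $\CZ_i^F$ be the partition function with the field set to zero on $F$.

Reflect the cluster attached to $S_n$ in the level $i/2$, as in \cite{LW18}. This shows that $\CZ_i/\CZ_0$ is the probability, for constant data, that no component of $\{h<i/2\}$ joins $S_n$ to $S'_n$. The ratio is therefore at most one, and it is bounded below by Lemma \ref{arm}(a). The same holds for $\CZ^F_i/\CZ^F_0$. Applying \eqref{rsd} outside $F$, we obtain the pointwise bound
\[
p_0\,p_{2j}\ \ge\ \Big(\frac{\CZ^F_j}{\CZ_0^F}\Big)^2\frac{\CZ_j^2}{\CZ_0\CZ_{2j}}\,p_j^2\ \ge\ c\,p_j^2 .
\]
Hence $p_j(E)\le Cp_0(E)^{1/2}$ for every event $E$.

So the conclusion of Lemma \ref{local}(a) transfers from constant data to our data. Every limit is therefore $\sigma\Gamma_O$ plus an independent harmonic function, which lies in $[0,j]$ by (M). By Lemma \ref{bdry}, its mean has boundary values $j$ and $0$ on the two parts of the boundary. Since these are its extreme possible values, it equals the deterministic harmonic extension.

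\emph{Step 2.} For (b), delete the boundary carrying $k$ inside small balls around the contact points, along with any small pieces left over. Keep the domain bounded by a distant boundary with data $k$. By (A), this increases $\E e^{h_n(f)}$, and Step 1 applies. As the balls shrink, the Green's function and the harmonic extension converge to those of $O$.

For (a), cut off the arcs carrying $k'$ by nearby crosscuts and pin these to $k'$. By (A) at level $k'$, this increases the mean. Applying (b) to small multiples of $f$ and letting the crosscuts approach the arcs gives $\limsup\E h_n(f)\le H(f)$ for $f\ge0$. Reflection gives the lower bound.

For (c), combine (a) and (b) with the lower bound in (G). This identifies the limiting Laplace transform for $f\ge0$, which determines the law.
\end{proof}

\section{Crossing Estimates}

\subsection{Crosscuts}

\begin{lemma}\label{rsw}
Let $O_n$ be quadrilaterals conformally equivalent to $\Hh\cap\{1<|z|<2\}$, converging to a nondegenerate limit. Let $I,J$ be the sides corresponding to the real segments, and let $\ell$ be a height. Put data $\ell+k$ on $I\cup J$ and $\ell$ on the other sides. Let $N$ be the event that no component of $\{h>\ell\}$ joins $I$ to $J$. Then $\limsup\p[N]\le p(k)$, where $p(\frac12)<1$ and $p(k)\to0$ along the integers.
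\end{lemma}

\begin{proof}
By compactness and monotonicity in $k$, it suffices to treat one convergent sequence. Subtract $\ell$. Let $C^I,C^J$ be the clusters attached to $I,J$, with masses $\nu^I,\nu^J$. For a bump $f$, let $m$ be the mean of $h(f)$ when the data are $k$ on $J$ and zero elsewhere.

Given $\eps\le\frac14$, we can choose a ball $F$, and $f$ supported in its concentric half, so that for large $n$:
\begin{itemize}
\item $m\ge(1-\eps)k$;
\item this mean drops below $k/2$ if we also pin to zero any path from $I$ to $F$.
\end{itemize}
Indeed, take $F$ close to $J$ and very small compared with its distance from $J$. For $k=\frac12$ use Lemma \ref{bdry}. For integer $k$ use Proposition \ref{two}(a), and note that $F$ does not depend on $k$.

Let $E$ be the event that $C^I$ meets $F$. By (A), $\E\nu^J(f)\ge m$. Again by (A), the conditional mean of $\nu^J(f)$ given $C^I$ is at most $m$ on $N$, and at most $k/2$ on $N\cap E$. Therefore
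\begin{equation}\label{rswineq}
\tfrac k4\,\p[N\cap E]\le\E[\nu^J(f)-m;\,N^c]\le(\eps k+C_f)\,\p[N^c]^{1/2}.
\end{equation}
For the last inequality, $\nu^J(f)$ is at most the conditional mean of $h(f)$ given both clusters, and $h$ is dominated by a field with constant data $\lceil k\rceil$.

To bound $\p[E]$ from below, we may by (A) set the data on $J$ to zero.

Let $k=\frac12$. By Lemma \ref{bdry}, $\nu^I$ has mean bounded below on a bump near $I$. So $C^I$ meets a fixed compact set with probability bounded below. By (G) and Proposition \ref{const},
\[
\sigma^2G_O(f,f)\le\var\,\nu^I(f)+\sigma^2\E G_{O\setminus C^I}(f,f)+o(1).
\]
Thus $\var\,\nu^I(f)$ is bounded below, and hence so is $\p[E]$. Now \eqref{rswineq} rules out $\p[N]\to1$.

Let $k$ be a large integer. Pin to zero a crosscut with both ends on $I$ that separates $F$ from the other three sides. This decreases $C^I$. The reflected form of Proposition \ref{two}(b) shows that $h(f)\ge ck$ with probability tending to one as $k\to\infty$. On $E^c$, however, $h(f)$ is conditionally centered with bounded variance. So $\p[E]\to1$, and \eqref{rswineq} gives $\limsup_k\limsup_n\p[N]\le4\eps$.
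\end{proof}

\begin{lemma}\label{cuts}
Let $O_n\to O$ be simply connected.
\begin{enumerate}
\item[(a)] There is an integer $k_0$ with the following property. Let $\ell$ be a height, $\xi\ge\ell+k_0$ and $\eps>0$. With probability tending to one as $n\to\infty$ and then $\delta\to0$, the conformal $\delta$-neighborhood of every boundary point is cut off by a crosscut of conformal diameter at most $\eps$ on which $h>\ell$.
\item[(b)] Map $O_n$ to $\Hh$. Suppose $|\xi|\le K$ and $\xi\ge\frac12$ on $[-1,1]$. With probability at least $1-\eps_K(\delta)-o(1)$, where $\eps_K(\delta)\to0$ as $\delta\to0$, the following hold. The boundary cluster of $\{h<-\frac12\}$ avoids $B(0,\delta)$, and some crosscut in $\{\delta<|z|<1\}$ on which $h>-\frac12$ separates $0$ from $\infty$.
\item[(c)] The crosscut in (b) also exists, with probability tending to one in the same sense, if $\xi\equiv0$.
\end{enumerate}
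\end{lemma}

\begin{proof}
Suppose first that $\xi\ge\ell$ everywhere and $\xi\ge\ell+k$ near a boundary point. Pin $m+1$ consecutive dyadic semicircles around this point to $\ell$. By (A), this makes crosscuts less likely, and it makes the half-annuli independent. So none of them contains a crosscut with probability at most $p(k)^m+o(1)$.

This proves (c). For (a), choose $k_0$ so that the failure probability at a given point is $O_\eps(\delta^2)$, and take a union bound over $O(1/\delta)$ points.

For (b), lower the data to $\frac12$ on $[-1,1]$ and to a height below $-K$ elsewhere. Let $C$ be the boundary cluster of $\{h<-\frac12\}$. Let $f$ be a bump at $i\sqrt\delta$ of relative size $\kappa$. By Proposition \ref{two}(a), $\E[\frac12-h(f)]=O(K\sqrt\delta)+o(1)$, and by (M) the conditional mean of $\frac12-h(f)$ given $C$ is nonnegative.

By Lemma \ref{arm}(b), $C$ meets the doubled support of $f$ with probability tending to zero as $\kappa\to0$. If $C$ misses that set but enters $B(0,\sqrt\delta)$, its harmonic measure from the support is bounded below. Proposition \ref{two}(a) then bounds the conditional mean below by an absolute constant. By Markov's inequality, $C$ avoids $B(0,\sqrt\delta)$ with high probability. After exploring $C$, all data are at least $-\frac12$, and the first paragraph applies in $\{\delta<|z|<\sqrt\delta\}$.
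\end{proof}

All vertices of a crosscut on which $h>-\frac12$ are positive. Hence no path of negative vertices in the triangulation can cross it.

\subsection{Conditioning on the Interface}

A \emph{Dobrushin domain} is what remains of a lattice domain with a positive and a negative boundary arc after we explore an initial part of its interface. We also allow the exploration of connected sets of positive values attached to the left side, and of negative values attached to the right side. The interface cannot cross such sets. By planarity, each remaining component has at most one positive and one negative boundary arc.

A \emph{$K$-sequence} is a sequence of Dobrushin domains, with maps to $(\Hh,0,\infty)$ whose inverses converge after translation and scaling, such that:
\begin{itemize}
\item the data lie in $[\frac12,K]$ on the left arc and in $[-K,-\frac12]$ on the right arc;
\item the field has a free field limit;
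\item removing the attached sets does not change the limiting domain or its marked points.
\end{itemize}
By Proposition \ref{two}(c), the domains of Theorem \ref{main} form a $K$-sequence.

The heights next to the interface are unbounded. The next result shows that a negligible further exploration restores all three properties.

\begin{proposition}\label{refresh}
For each $K$ there is $K'$ such that the following holds. Let $A_n$ be the interface of a $K$-sequence up to a stopping time, and let $A$ be its limit. Then $|H_A|\le K'$. Moreover, there are stopping sets $\hat A_n\supset A_n$, obtained by attaching sets as above, with these properties.
\begin{enumerate}
\item[(i)] The data left by $\hat A_n$ have absolute value in $[\frac12,K']$.
\item[(ii)] Seen from any point outside $A$, the domains $O_n\setminus\hat A_n$ and $O_n\setminus A_n$ have the same limit, with the same positive and negative arcs.
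\item[(iii)] The conditional law of the field given $\CF_{\hat A_n}$ has a free field limit in $O\setminus A$, with boundary function $H_A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a height $L_0\ge K+k_0$, and put $L_1=L_0+k_0$ and $K'=L_1+k_0$. Let $A_n'$ be $A_n$ together with the clusters of $\{|h|>L_1\}$ attached to it. We call these clusters \emph{decorations}.

\emph{Step 1: the bound.} Let $C_n$ be the boundary cluster of $\{h<L_0\}$ in $O_n$, and let $C$ be its limit. The components of its complement have constant data $L_0$, so $H_C\le L_0$ as a distribution.

Every triangle of $A_n$ has a vertex joined to the boundary by negative vertices. The same is true of every vertex of a negative decoration. A positive decoration starts next to such a vertex, and cannot cross a crosscut on which $h<L_1$. Apply Lemma \ref{cuts}(a) and its reflection in each component of $O\setminus C$. It follows that $A'_n$ avoids any given compact subset of that component, with probability tending to one.

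Hence $A'\subset C$, and $H_{A'\cup C}=H_C\le L_0$. Taking conditional expectations and using symmetry gives $|H_A|,|H_{A'}|\le L_0$. By Lemma \ref{arm}(b), a fixed point is almost surely outside $A'$.

\emph{Step 2: decorations are negligible.} Run Brownian motion from a point $w\notin A'$ until it is at distance $\delta$ from the boundary of $O_n\setminus A_n'$. Let $z$ be its position, and let $V$ be the component of $B(z,\sqrt\delta)\setminus(A_n'\cup\partial O_n)$ containing $z$.

If $V$ meets both the positive and the negative arc, then $z$ lies on a crosscut of diameter at most $2\sqrt\delta$ joining them. In that case $z$ is within conformal distance $O(\delta^{1/4})$ of one of the two junction points. This has probability tending to zero with $\delta$.

Otherwise, suppose that all the boundary met by $V$ belongs to decorations. Its data are then all $L_1$ or all $-L_1$. By Lemma \ref{bdry}, the conditional mean near $z$ has absolute value at least $L_1-o_\delta(1)$, contradicting $|H_{A'}|\le L_0$.

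So with probability tending to one as $n\to\infty$ and then $\delta\to0$, the Brownian path can be continued within $B(z,\sqrt\delta)$ to $A_n\cup\partial O_n$ without meeting a decoration. Two Brownian paths from $w$ follow any prescribed crosscut through $w$ with positive probability. Hence every crosscut of a component of $O\setminus A$ is approximated by crosscuts that avoid all decorations. The conformal diameters of the decorations therefore tend to zero. This gives (i) and (ii) for $A'_n$.

\emph{Step 3: revealing $H_A$.} In $O_n\setminus A_n'$, explore the boundary clusters of $\{|h|>\frac12\}$, but only within spherical distance $r$ of the boundary. Call the places where this exploration is cut off the \emph{front}. Then explore the clusters of $\{|h|>K'\}$ attached to the front. Call the result $A_n^r$. It satisfies (i).

By Lemma \ref{cuts}(a), the added sets have vanishing conformal thickness as $r\to0$. By Lemma \ref{cuts}(b), they do not travel along the arc of the opposite sign. So (ii) holds for $A_n^{r_n}$ whenever $r_n\to0$.

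Fix $r$, a component of $O\setminus A$, and a point $w$ in it. Let $f_s$ be a bump, radial in conformal coordinates centered at $w$, supported at conformal distance between $s$ and $2s$ from the boundary. Then $H_A(f_s)=H_A(w)$ and $G_A(f_s,f_s)\to0$ as $s\to0$. So it suffices to show that $h_n(f_s)$ is close to an $\CF_{A^r_n}$-measurable variable for small $s$.

Split $f_s$ into its parts along the two arcs, and consider the positive arc. Fix an interior point of this arc. With high probability as $s\to0$, its conformal $\sqrt s$-neighborhood is reached neither by the front, nor by the clusters attached to the front, nor by a negative cluster. This follows from Lemma \ref{cuts}(a) and (b). All the data in this neighborhood are then exactly $\frac12$.

Let $h^\pm$ be the fields in $O_n\setminus A^r_n$ that keep the data equal to $\frac12$ and replace all other data by $\pm K'$. Both $h$ and the field with constant data $\frac12$ lie between $h^-$ and $h^+$. By (A) and Proposition \ref{two}(a), the mean of $h^+-h^-$ against this part of $f_s$ tends to zero with $s$. The field with constant data has vanishing variance against it, by (G). This proves the claim.

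Finally, take $\hat A_n=A_n^{r_n}$, with $r_n\to0$ slowly enough for countably many points $w$. Then $H_A$ is asymptotically $\CF_{\hat A_n}$-measurable, and (iii) follows from Lemma \ref{local}(b).
\end{proof}

\section{Limits of the Exploration}

We transport everything to $\Hh$ and parameterize the interface by capacity. Write $Z_t(z)=g_t(z)-W_t$.

For $s\le t$, let $[\ell_t(s),r_t(s)]$ be the image under $g_t$ of the boundary drawn during $[s,t]$. These endpoints are continuous in $s$, $t$ and $W$. We call $(\ell_t(0),W_t)$ the \emph{new left boundary}, and $(W_t,r_t(0))$ the \emph{new right boundary}.

Let $A_t$ be the limit of $\gamma_n[0,t]$, and put $H_t=H_{A_t}$. Let $u_t\in L^\infty(\R)$ be the boundary values of $H_t\circ g_t^{-1}$. Let $\CL_K$ be the set of all limit laws of $(W_t,u_t)_{t\ge0}$ arising from $K$-sequences. We use locally uniform convergence in $t$ and the weak-$*$ topology for $u_t$.

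\begin{proposition}\label{class}
The driving functions of a $K$-sequence are tight, and every limit has the following properties.
\begin{enumerate}
\item[(L1)] There is a Brownian motion $B$ such that, with $F_t$ analytic and $\im F_t=\pi H_t$,
\begin{equation}\label{ito}
dF_t(z)=-4\lambda\,\frac{dB_t}{Z_t(z)},\qquad z\in\Hh\setminus\CK_t .
\end{equation}
Boundary values are transported by the Loewner flow until they are swallowed.
\item[(L2)] $|u_t|\le K'$. Moreover, $u_t\ge\frac12$ to the left of $W_t$ and $u_t\le-\frac12$ to its right.
\item[(L3)] For real $v\neq0$, the probability that some hull meets $B(v,\theta|v|)\cap\Hh$ without containing it tends to zero with $\theta$, uniformly over $\CL_K$. The same holds conditionally after any stopping time, in the coordinates $Z_t$.
\item[(L4)] $\CL_K$ is compact and invariant under scaling. For fixed $s$, the conditional law of the recentered future given the past is a mixture of laws in $\CL_{K'}$.
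\end{enumerate}
\end{proposition}

\begin{proof}
At a stopping time, apply Proposition \ref{refresh}(i),(ii) and then Lemma \ref{cuts}(b) or its reflection. In the coordinates at that time,
\begin{equation}\label{avoid}
\limsup_n\p[\text{the future interface enters }B(v,\theta|v|)]\le\eps_K(\theta)\longrightarrow0\quad(\theta\to0).
\end{equation}

We deduce tightness as in \cite{KS17}. Suppose $W$ moves by $r$ within time $\theta^2r^2$. The new hull has height at most $2\theta r$ and radius at least $cr$, so it passes within $2\theta r$ of one of the points $\pm cr/2$. By \eqref{avoid} and Aldous' criterion, the driving functions are tight. Passing to the limit in \eqref{avoid} gives (L3) at time zero.

By \eqref{expmart}, the processes $H_t(z)$ have continuous versions which are martingales, with covariations $\sigma^2(G_{A_0}-G_{A_t})(z,z')$. Hadamard's formula reads
\[
dG_{A_t}(z,z')=-\tfrac2\pi\,\im(Z_t(z)^{-1})\,\im(Z_t(z')^{-1})\,dt .
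\]
Since $\sigma\sqrt{2/\pi}=4\lambda/\pi$, this gives \eqref{ito}. Its right side extends analytically, with real values, across unswallowed parts of the boundary. So the boundary values there do not change.

Property (L2) follows from Proposition \ref{refresh}, (M) and Proposition \ref{two}(a).

The estimates above are uniform, so $\CL_K$ is tight. It is closed by a diagonal argument, since local set couplings pass to the limit. Scaling amounts to changing the conformal maps.

For $r\le s$, the function $H_r$ is determined by $A_r$, $A_s$ and $H_s$, because the zero-boundary part of the field outside $A_s$ has no trace on $A_r$. By Proposition \ref{refresh}(iii), the whole past is therefore asymptotically determined by $\CF_{\hat A_n}$. The conditional laws given $\CF_{\hat A_n}$ form $K'$-sequences, which proves (L4). Approximating a stopping time from above by discrete ones completes (L3).
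\end{proof}

For $w\in\Hh$, let $\zeta_\theta(w)$ be the first time that $\sin\arg Z_t(w)\le\theta$. Since $\partial_t(\im Z_t)^2=-4\sin^2\arg Z_t$,
\begin{equation}\label{zeta}
\zeta_\theta(w)\le(\im w)^2/(4\theta^2).
\end{equation}
The martingale $H_t(w)$ is bounded, so \eqref{ito} gives $\E\int_0^{\zeta_\theta}|Z_t(w)|^{-2}dt\le C_K/\theta^2$. Hence $\im Z_t(w)/\im w$ is bounded below in probability up to time $\zeta_\theta(w)$, uniformly over $\CL_K$ and $w$.

At time $\zeta_\theta(w)$, apply \eqref{avoid} or (L3) to the ball of radius $\sqrt\theta|Z_t(w)|$ centered at the real part of $Z_t(w)$. We obtain, on the lattice as $n\to\infty$ and also in the limit:
\begin{enumerate}
\item[(L5)] The supremum over later times of the harmonic measure from $w$ of the boundary drawn after $\zeta_\theta(w)$ tends to zero in probability as $\theta\to0$, uniformly.
\end{enumerate}

\section{The Height Gap}

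Fix $M>0$. An interval is \emph{flat} at time $t$ if $u_t=M$ almost everywhere on it. A law is \emph{left-flat} if almost surely $u_t=M$ on $(-\infty,W_t)$ for all $t$. It is \emph{right-flat} if almost surely $u_t=-M$ on $(W_t,\infty)$ for all $t$.

\subsection{Flat Limits}

\begin{proposition}\label{flat}
Suppose that a law in $\CL_K$ satisfies $|u_t|\le M$ on the new boundary. Suppose also that the essential supremum of $u_t$ on the new left boundary, over all times and outcomes, is $M$. Then for some $K''$ there is a left-flat law in $\CL_{K''}$ with $|u_t|\le M$ on the new boundary. If the original law is right-flat, the new one can be taken right-flat too. The same holds with the sides exchanged.
\end{proposition}

\begin{proof}
Let $\CS$ be the set of laws in $\CL_{K'}$ with $|u_t|\le M$ on the new boundary. If the original law is right-flat, require right-flatness as well. These conditions are closed and are preserved by scaling and conditioning. So $\CS$ is compact and scale invariant, and the conditional laws of our process are mixtures of laws in $\CS$.

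\emph{Step 1: some law in $\CS$ has a flat interval in its new left boundary with positive probability.}

Suppose not. Given $c,\eps,\theta>0$, say that $w\in\Hh$ \emph{succeeds} at time $t$ if one of the following holds.
\begin{enumerate}
\item[(a)] $t\le\zeta_\theta(w)$, and the new left boundary contains an interval of harmonic measure at least $c$ from $g_t(w)$ on which the average of $M-u_t$ is at most $\eps$.
\item[(b)] $t>\zeta_\theta(w)$, and the boundary drawn after $\zeta_\theta(w)$ has harmonic measure at least $c$ from $w$.
\end{enumerate}
For any $c,p>0$, we can choose $\theta$ and then $\eps$ so that every $w$ succeeds with probability at most $p$ under every law in $\CS$. For (b), this is (L5). For (a), scale so that $|w|=1$. By \eqref{zeta} and the estimate after it, outside an event of small probability $t$ is bounded and the length of the interval is bounded below. The existence of such an interval is a closed event, which decreases as $\eps\downarrow0$ to the existence of a flat interval. Compactness of $\CS$ gives the claim.

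Return to the original law. For every $\eps'>0$ there is a time $T$ such that, with positive probability, $u_T$ has a Lebesgue point $v$ in the new left boundary with $u_T(v)>M-\eps'$. Put $s_j=5^{-j}$, and consider only large $j$. Choose times $t_j'<t_j$ with
\[
\ell_T(t'_j)=v-3s_j,\qquad \ell_T(t_j)=v-2s_j .
\]

Choose $w_j$ so that $g_T(w_j)$ is within hyperbolic distance $1/10$ of $v-\frac92s_j+\frac i2s_j$. We can take $w_j$ in a grid $2^{-k_j}\Z^2$ whose mesh is comparable to the distance from $w_j$ to $\CK_T\cup\R$. By Koebe's theorem, $|k_{j+1}-k_j|\le C$ and $|w_{j+1}-w_j|\le C2^{-k_j}$. So from a given first pair $(w_j,k_j)$ there are at most $C_0^N$ possible chains of length $N$, where $C_0$ is absolute.

We claim that $w_j$ succeeds by time $t_j$ for the process restarted at any time $s$ with $\ell_T(s)\le v-5s_j$. Here $c$ is absolute and $\eps=C\eps'$. Let $\zeta$ be the time $\zeta_\theta(w_j)$ for the restarted process, on the original clock.
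\begin{itemize}
\item Suppose $\zeta<t'_j$. Then $[v-3s_j,v-2s_j]$ is drawn after $\zeta$. Its harmonic measure from $w_j$ is at least $c$ at time $T$, and hence also at time $t_j$. So (b) holds at time $t_j$.
\item Suppose $\zeta\ge t'_j$. The average of $M-u_T$ on $[v-5s_j,v-4s_j]$ is at most $2\eps'$. The map $g_{t'_j}\circ g_T^{-1}$ extends univalently to the complement of $[v-3s_j,\infty)$, so it has bounded distortion on this interval. By (L1), (a) holds at time $t'_j$.
\end{itemize}

Now fix a deterministic chain $w_1,\dots,w_N$ and an integer $m$. Let $\tau_0=0$. Let $\tau_j$ be the first multiple of $2^{-m}$ by which $w_j$ has succeeded for the process restarted at $\tau_{j-1}$. By (L4), $\p[\tau_N<\infty]\le p^N$.

On the other hand, $\ell_T(t_j)<v-5s_{j+1}$. So along the chain constructed above, the claim shows by induction that $\tau_N<\infty$ for all large $m$. By Fatou's lemma and a union bound, the probability that such a chain of length $N$ starts at a given pair is at most $(C_0p)^N$.

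Choose $p<1/C_0$, then $\theta$ and $\eps$, and finally $\eps'=\eps/C$. Letting $N\to\infty$ and summing over the countably many first pairs shows that almost surely there is no such $v$. This contradiction proves Step 1.

\emph{Step 2: a flat interval is swallowed all at once.}

Take a law in $\CS$ and a time $s$. Let $v_1<v_2$ be interior points of a flat interval of the new left boundary at time $s$, and let $Y_1(t),Y_2(t)$ be their images under the flow. By (L1),
\[
N_t=\int(M-u_t(v))\,\frac{Y_2-Y_1}{(v-Y_1)(v-Y_2)}\,dv
\]
is a continuous local martingale until $v_2$ is swallowed. Indeed, it is the difference of the values of $F_t$ at the two points.

The integrand is nonnegative on the new left boundary, and $M-u_t\ge M$ to the right of $W_t$. The contribution of $(-\infty,\ell_t(0))$ is bounded in absolute value by a constant times
\[
\log\frac{Y_2-\ell_t(0)}{Y_1-\ell_t(0)},
\]
which decreases under the flow. Therefore
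\[
N_t\ge M\log\frac{W_t-Y_1}{W_t-Y_2}-C,
\]
with $C$ determined at time $s$. A local martingale that is bounded below converges. So $v_2$ cannot be swallowed strictly before $v_1$.

\emph{Step 3: zooming in.}

Take the law from Step 1, and let $I$ be an open flat interval in the new left boundary at a time $T$. By (L1) and continuity, we may take $T$ rational. Let $s$ be a rational time with $\ell_T(s)\in I$. Let $v\le W_s$ be the supremum of the points to the left of $W_s$ that are not swallowed by time $T$. By (L1), an interval with right endpoint $v$ is flat at time $s$.

Suppose $v<W_s$. By Step 2, $v$ is the right endpoint of a maximal flat interval. There are countably many such endpoints, all determined at time $s$. By (L3), almost surely none of them is the leftmost swallowed point at a later time. Thus $v=W_s$.

The times $s$ with $\ell_T(s)\in I$ form a nonempty open interval. It follows that there are $\delta>0$ and $s_0<s_1$ such that $E_{s_1}$ has positive probability, where
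\[
E_s=\{(W_t-\delta,W_t)\text{ is flat at every time }t\in[s_0,s]\}.
\]
The function $s\mapsto\p[E_s]$ is monotone, so it has a continuity point $s\in(s_0,s_1)$. Almost surely on $E_s$, the event $E_t$ holds for some $t>s$.

Condition at time $s$. By (L4), we obtain a law in some $\CL_{K''}$ under which $(W_t-\delta,W_t)$ is almost surely flat for all small $t$. Scale it up by factors tending to infinity. Any subsequential limit is left-flat and keeps the constraints defining $\CS$.
\end{proof}

\subsection{Flipping the Sign Clusters}

\begin{proposition}\label{flip}
Let a law in $\CL_K$ be left-flat. Then for some $t$, with positive probability, $u_t=-M$ on a subset of positive measure of the new right boundary.
\end{proposition}

\begin{proof}
Take a $K$-sequence with this limit. Let $C^+$ be the cluster of $\{h>0\}$ attached to the left arc, and $C^-$ the cluster of $\{h<0\}$ attached to the right arc. We include these arcs in the clusters, and put $C=C^+\cup C^-$. Define
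\[
\hat h=h\text{ on }C,\qquad \hat h=-h\text{ off }C .
\]
Exploring $C$ leaves zero data, so $\hat h$ has the same law as $h$. Let $\gamma,\hat\gamma$ be the two interfaces.

\emph{Step 1: a hole between the two clusters.}

Explore $C^+$ first. The conditional mean off $C^+$ is bounded and nonpositive, and its limit is harmonic. By Lemma \ref{bdry}, the limit vanishes in any component in which the right arc has zero harmonic measure. The mass on $C^+$ is nonnegative, while $H_0<0$ near the right arc. So with positive probability there is a limiting component $O'$ in which the right arc has positive harmonic measure.

This component is not all of $\Hh$, since $H_0>0$ near the left arc. Hence $\partial O'$ contains a point $z\in\Hh$ of the limit of $C^+$.

Given $C^+$, the cluster $C^-$ is dominated, by (A), by a boundary cluster in the original domain with constant data. By Lemma \ref{arm}(b), it avoids a small ball around $z$ with probability at least $\frac12$. Take a point of $O'$ in that ball, much closer to $z$ than its radius. Both $C^+$ and $C^-$ have positive harmonic measure from this point.

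Thus there is a deterministic point $w$ with the following property. With probability bounded below, the component of the complement of $C$ containing $w$ is macroscopic, and both of its arcs have harmonic measure bounded below. We call this component the \emph{hole}.

\emph{Step 2: a common arc.}

The hole has zero data. Apply Lemma \ref{cuts}(c) and its reflection in two disjoint ranges of scales around the junction point through which the interfaces enter. With conditional probability at least $\frac12$, there are two crosscuts from $C^+$ to $C^-$ that separate this junction from $w$. The first consists of positive vertices and the second of negative vertices, and they lie at conformal distance bounded below from the junction.

The interface $\gamma$ touches $C^-$ at the end of the first crosscut. Later it touches $C^+$ at the end of the second. In between, it contains a segment running from a triangle with a vertex in $C^-$ to a triangle with a vertex in $C^+$, whose intermediate triangles have no vertex in $C$. Call this segment the \emph{bridge}. Its far side, which faces $w$, is negative.

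All edges crossed by the bridge also change sign under $\hat h$. For $\hat h$, the near side is negative and is adjacent to $C^-$ at one end. The far side is positive and is adjacent to $C^+$ at the other end. So the bridge is also a segment of $\hat\gamma$. Its far side is the \emph{right} side of $\gamma$ and the \emph{left} side of $\hat\gamma$. Neither curve can pass beyond the bridge before completing it, because neither can cross $C$.

\emph{Step 3: comparing boundary values.}

The bridge separates $w$ from an arc of the hole whose harmonic measure is bounded below. So with probability bounded below, a Brownian motion $X$ from $w$ hits the far side of the bridge before it hits $C$, or either curve run up to the completion of the bridge.

By (L5) and \eqref{zeta}, with high probability both curves draw the point hit at bounded capacity times. By tightness of the driving functions, continuing either curve for a short capacity time is unlikely to change the exit point of $X$. Rounding to a fine grid of times, we find deterministic $t,\hat t$ such that the following has positive probability in the joint limit:
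\begin{itemize}
\item $X$ exits the complements of $A_t$, of $\hat A_{\hat t}$, and of $A'=A_t\cup\hat A_{\hat t}\cup C$ at the same time;
\item it exits through the new right boundary of the first chain, and through the left boundary of the second.
\end{itemize}

The set $A'$ is a limit of stopping sets for both fields. The sum $\Phi+\hat\Phi$ is determined by the exploration of $C$ and is supported on $C$. Hence $\hat H_{A'}=-H_{A'}$ off $A'$. Applying Lemma \ref{samevalue} to each field gives $U_{A_t}=-\hat U_{\hat A_{\hat t}}$ on this event. The second chain is left-flat, so $U_{A_t}=-M$.
\end{proof}

\subsection{The Value of the Gap}

\begin{theorem}\label{gap}
For every law in $\CL_K$, the essential supremum of $|u_t|$ on the new boundary equals $\lambda$.
\end{theorem}

\begin{proof}
Call it $M$. By (L2), $\frac12\le M\le K'$. By symmetry, assume it is attained on the left. Proposition \ref{flat} gives a left-flat law with $|u_t|\le M$ on the new boundary. By Proposition \ref{flip}, the essential supremum of $-u_t$ on its new right boundary is $M$. Proposition \ref{flat} with the sides exchanged now gives a law that is both left-flat and right-flat.

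For this law, $F_t=2M\log Z_t$ up to a constant. The coefficient of $1/z$ in \eqref{ito} gives $W=(2\lambda/M)B$. By It\^o's formula, $\log Z_t$ has drift $2(1-\lambda^2/M^2)Z_t^{-2}$. This drift vanishes by \eqref{ito}, so $M=\lambda$.
\end{proof}

\section{Completing the Proof}

Take any subsequential limit for the domains of Theorem \ref{main}.

\subsection{Boundary Values}

We show that $u_t=\lambda$ on the new left boundary and $u_t=-\lambda$ on the new right boundary.

We use the following continuum set $\A$. Draw the level line $\eta$ of $\Phi$. In each complementary component whose old boundary value lies in $(-\lambda,\lambda)$, add the two-valued set with values $\pm\lambda$. From \cite{ASW,ALSa} and \cite[Section 3.2]{AS18} we recall these facts.
\begin{itemize}
\item $\A$ is a local set, determined by $\Phi$, with bounded $H_\A$.
\item Each component of $\Hh\setminus\A$ is a Jordan domain touching $\R$, in which either $H_\A\ge\lambda$ or $H_\A\le-\lambda$.
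\item Inside $\Hh$, the boundary of such a component consists of simple arcs. Each arc separates two components and has boundary values $\lambda$ and $-\lambda$ on its two sides.
\end{itemize}
Only finitely many components meet a given compact subset of $\Hh$. This follows from the local finiteness of first passage sets \cite{ALSb}, since each component is a complementary component of a first passage set. Thus $\A$ is a single simple arc near each of its points in $\Hh$.

The union $A_t\cup\A$ is again a local set with bounded harmonic function \cite{SS13,ASW}. By (L5), Lemma \ref{samevalue} and Theorem \ref{gap}, $|U_{A_t}|\le\lambda$ whenever Brownian motion exits through $A_t\cap\Hh$.

Consider a point $z$ in a component where $H_\A\ge\lambda$, and run Brownian motion from $z$ until it hits $A_t\cup\A\cup\R$. If it exits the component at that time, Lemma \ref{samevalue} gives $U_{A_t\cup\A}=U_\A$. Otherwise $U_{A_t\cup\A}=U_{A_t}\le\lambda$, which is at most $H_\A$ at the exit point. Hence $H_{A_t\cup\A}(z)\le H_\A(z)$.

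The two sides have the same conditional mean given $\A$, so they are equal. By \eqref{expmart}, the Green's function is unchanged, so $A_t$ does not enter the component. The negative components are symmetric. Therefore $A_t\cap\Hh\subset\A$.

By (L3) and Fubini's theorem, the part of the new boundary that lies on $\R$ has zero harmonic measure. Near almost every other point of it, $A_t$ coincides with an arc of $\A$, because $A_t$ is connected to $\R$. Restart the Brownian motion shortly before its exit and apply Lemma \ref{samevalue}. This gives $U_{A_t}=\pm\lambda$, and (L2) determines the sign.

\subsection{The Driving Function}

Put $V^L_t=\ell_t(0)$ and $V^R_t=r_t(0)$. We now know that, up to a constant,
\[
F_t=(a-\lambda)\log(g_t-V^L_t)+2\lambda\log(g_t-W_t)+(b-\lambda)\log(g_t-V^R_t).
\]
The coefficient of $1/z$ in \eqref{ito} gives the first equation of \eqref{sde}, with $\rho_L=a/\lambda-1$ and $\rho_R=b/\lambda-1$.

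The process $V^R$ is nondecreasing and follows the Loewner flow while $Y=V^R-W$ is positive. So $dV^R=2Y^{-1}\mathbf 1_{Y>0}\,dt+dk$, where $dk$ is carried by $\{Y=0\}$. The nonnegative semimartingale $Y$ has quadratic variation $4t$, so $\{Y=0\}$ has zero Lebesgue measure.

Since $\int_0^tds/Y_s<\infty$, the local time of $Y$ at zero vanishes. Hence $\int\mathbf 1_{Y=0}\,dY=0$. At positive times $V^L<V^R$, so $dV^L$ does not charge $\{Y=0\}$. We obtain $(1+\rho_R/2)\,dk=0$, and so $k=0$. The same argument applies to $V^L$.

Thus \eqref{sde} holds. By the uniqueness recalled in Section \ref{levellines}, the limiting chain is generated by the level line $\eta$ of $\Phi$.

\subsection{Uniform Convergence}

We use both directions of exploration, an idea of Sheffield and Sun \cite{ShS12}. The reversal of $\gamma_n$ is the interface of $-h_n$ from $y$ to $x$. By what we have proved, its Loewner chain converges to that of the reversal of the same curve $\eta$. Couple so that both convergences hold almost surely, and parameterize $\eta$ by capacity on $[0,\infty]$.

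For a point $z\in\gamma_n$, let $t_n(z)$ be the capacity of the part before $z$. Define $s_n(z)$ by requiring that the part after $z$ has the same reversed capacity as $\eta[s_n(z),\infty]$. Both functions increase along $\gamma_n$.

Run Brownian motion from a rational point $w$. Suppose that it exits $\Hh\setminus\eta$ at $\eta(r)$, and let $z_n$ be its exit point from $\Hh\setminus\gamma_n$. By (L5), with high probability $z_n$ is drawn before $\zeta_\theta(w)$. Its image under the Loewner map at that time converges, and so do the points $\ell_{\zeta_\theta}(t)$ and $r_{\zeta_\theta}(t)$. Hence $t_n(z_n)\to r$ in probability.

The reversed exploration gives $s_n(z_n)\to r$ in the same way. The times $r$ obtained from countably many Brownian motions are dense in $[0,\infty]$. By monotonicity, the distance between $t_n$ and $s_n$ in $[0,\infty]$ tends to zero uniformly along $\gamma_n$.

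Finally, suppose $z_n\in\gamma_n$ and $t_n(z_n)\to t$, so that $s_n(z_n)\to t$ as well. By continuity of the Loewner flow, every limit point of $z_n$ lies in the closed hull of $\eta[0,t]$ and in the closed reversed hull of $\eta[t,\infty]$. Since $\eta$ is simple, these hulls meet only at $\eta(t)$. Thus the spherical distance from $z$ to $\eta(t_n(z))$ tends to zero uniformly over $z\in\gamma_n$.

By Rad\'o's theorem, the uniformizing maps of $D_n$ converge uniformly up to the boundary. The convergence therefore also holds in $D$. Together with Proposition \ref{two}(c), this proves Theorem \ref{main}. \qed

\begin{thebibliography}{99}
\bibitem{AHPS} M. Aizenman, M. Harel, R. Peled and J. Shapiro. Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models. arXiv:2110.09498.
\bibitem{ALSa} J. Aru, T. Lupu and A. Sep\'ulveda. First passage sets of the 2D continuum Gaussian free field. \emph{Probab. Theory Related Fields} 176 (2020).
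\bibitem{ALSb} J. Aru, T. Lupu and A. Sep\'ulveda. The first passage sets of the 2D Gaussian free field: convergence and isomorphisms. \emph{Comm. Math. Phys.} 375 (2020).
\bibitem{AS18} J. Aru and A. Sep\'ulveda. Two-valued local sets of the 2D continuum Gaussian free field: connectivity, labels, and induced metrics. \emph{Electron. J. Probab.} 23 (2018).
\bibitem{ASW} J. Aru, A. Sep\'ulveda and W. Werner. On bounded-type thin local sets of the two-dimensional Gaussian free field. \emph{J. Inst. Math. Jussieu} 18 (2019).
\bibitem{ADHLMa} E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu. Conformal invariance of the six-vertex model's height function. arXiv:2610.07454.
\bibitem{ADHLMb} E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu. Conformal invariance of the planar four-state Potts model and its random-cluster representation. arXiv:2610.08507.
\bibitem{BPR} R. Bauerschmidt, J. Park and P.-F. Rodriguez. The Discrete Gaussian model, I and II. \emph{Ann. Probab.} 52 (2024).
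\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu. Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$. arXiv:2603.06268.
\bibitem{FS81} J. Fr\"ohlich and T. Spencer. The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Comm. Math. Phys.} 81 (1981).
\bibitem{KS17} A. Kemppainen and S. Smirnov. Random curves, scaling limits and Loewner evolutions. \emph{Ann. Probab.} 45 (2017).
\bibitem{Lam22} P. Lammers. A dichotomy theory for height functions of the BKT transition. arXiv:2211.14365.
\bibitem{LO24} P. Lammers and S. Ott. Delocalisation and absolute-value-FKG in the solid-on-solid model. \emph{Probab. Theory Related Fields} 188 (2024).
\bibitem{L16} T. Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.} 44 (2016).
\bibitem{LW18} T. Lupu and W. Werner. The random pseudo-metric on a graph defined via the zero-set of the Gaussian free field on its metric graph. \emph{Probab. Theory Related Fields} 171 (2018).
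\bibitem{M10} J. Miller. Universality for SLE(4). arXiv:1010.1356.
\bibitem{MS16} J. Miller and S. Sheffield. Imaginary geometry I: interacting SLEs. \emph{Probab. Theory Related Fields} 164 (2016).
\bibitem{MSW17} J. Miller, S. Sheffield and W. Werner. CLE percolations. \emph{Forum Math. Pi} 5 (2017).
\bibitem{OAIa} OpenAI. BKT universality for height and planar spin fields. Preprint, github.com/openai/math, September 2026.
\bibitem{OAIb} OpenAI. Uniform real Lipschitz surfaces on the triangular lattice. Preprint, github.com/openai/math, September 2026.
\bibitem{RS17} O. Regev and N. Stephens-Davidowitz. An inequality for Gaussians on lattices. \emph{SIAM J. Discrete Math.} 31 (2017).
\bibitem{SS09} O. Schramm and S. Sheffield. Contour lines of the two-dimensional discrete Gaussian free field. \emph{Acta Math.} 202 (2009).
\bibitem{SS13} O. Schramm and S. Sheffield. A contour line of the continuum Gaussian free field. \emph{Probab. Theory Related Fields} 157 (2013).
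\bibitem{S05} S. Sheffield. \emph{Random surfaces}. Ast\'erisque 304 (2005).
\bibitem{ShS12} S. Sheffield and N. Sun. Strong path convergence from Loewner driving function convergence. \emph{Ann. Probab.} 40 (2012).
\bibitem{WW17} M. Wang and H. Wu. Level lines of Gaussian free field I: zero-boundary GFF. \emph{Stochastic Process. Appl.} 127 (2017).
\end{thebibliography}

\end{document}
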